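\documentclass[11pt]{amsart}
\usepackage[margin=1.45in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{eucal}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\DeclareMathOperator{\Hom}{\mathsf{Hom}}
\DeclareMathOperator{\End}{\mathsf{End}}
\DeclareMathOperator{\Ext}{\mathsf{Ext}}
\DeclareMathOperator{\add}{\mathsf{add}}
\DeclareMathOperator{\proj}{\mathsf{proj}}
\DeclareMathOperator{\cell}{\mathsf{cell}}
\DeclareMathOperator{\cone}{\mathsf{cone}}
\DeclareMathOperator{\gldim}{\mathsf{gl.dim}}
\DeclareMathOperator{\domdim}{\mathsf{dom.dim}}
\let\mod\relax
\DeclareMathOperator{\mod}{\mathsf{mod}}
\DeclareMathOperator{\stmod}{\underline{\mathsf{mod}}}
\newcommand{\op}{\mathsf{op}}
\newcommand{\A}{\mathcal{A}}
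\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\TT}{\mathbb{T}}

\begin{document}

\title[Stable categories of abelian categories]{Algebraic triangulated categories are stable module categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every algebraic triangulated category over a field is the stable category of a Frobenius abelian category. In fact, it is the stable category of finitely presented modules over a simple algebra which is coherent and self-FP-injective on both sides. The main tool is a theorem which extends a $t$-structure along the free attachment of a morphism to a dg category. As a consequence, for every positive integer $n$, we determine the stable categories of the $n$-abelian categories that have enough projectives and injectives and in which these two classes coincide. They are precisely the $n$-cluster tilting subcategories of algebraic triangulated categories. In particular, every $n$-cluster tilting object of such a category comes from an $n$-abelian category with an additive generator. We also show that the stable categories of $0$-abelian categories, in contrast, are subject to an Ore condition.
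\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{section.1}

This paper takes up the study of the stable categories of abelian and higher abelian categories from Gulisz's paper \cite{Gulisz0}, and asks which categories occur in this way. We begin with some background.

In \cite[Section 4]{Gulisz0}, Gulisz proved that the injectively stable category of a $0$-abelian category with enough injectives has $0$-cokernels. He obtained a parallel result for abelian categories of finite global dimension, and asked when their stable categories are $n$-abelian in the sense of Jasso \cite{Jasso}. Behind such results lies a general question: what restrictions does the existence of kernels and cokernels in a category impose on its stable category?

The most important case of this question is also the oldest one. An abelian or exact category is \textit{Frobenius} if it has enough projectives and enough injectives, and the two classes coincide. By the work of Heller \cite{Heller} and Happel \cite{Happel}, its stable category is triangulated. Following Keller \cite{Keller}, a triangulated category is called \textit{algebraic} if it is the stable category of a Frobenius \emph{exact} category. This class contains the homotopy categories, derived categories, singularity categories and cluster categories of algebra and algebraic geometry. Frobenius \emph{abelian} models are known for much more special categories. Famous instances are the bounded derived categories of projective spaces \cite{BGG} and of finite dimensional algebras of finite global dimension \cite{Happel}. The usual models, such as complexes with the degreewise split exact structure, or maximal Cohen--Macaulay modules \cite{Buchweitz}, are seldom abelian.

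Our main result is that, over a field, there is no difference between the two classes. Moreover, the abelian category can be taken to be a category of modules.

\begin{theorem}\label{theorem.main}
Let $\T$ be an essentially small algebraic triangulated category over a field $k$. Then $\T$ is triangle equivalent to the stable category of a Frobenius abelian category. More precisely, there is a simple $k$-algebra $\Lambda$, coherent and self-FP-injective on both sides, and a triangle equivalence $\stmod \Lambda \approx \T$.
\end{theorem}

Here $\stmod \Lambda$ is the stable category of finitely presented $\Lambda$-modules. We do not assume that $\T$ has a generator, that it is idempotent complete, or that its morphism spaces are finite dimensional.

Theorem \ref{theorem.main} also bears on higher homological algebra. For $n \geqslant 1$, the $n$-abelian categories are the $n$-cluster tilting subcategories of abelian categories, see \cite{EN, Jasso, Kvamme}. For $n \geqslant 2$ these are hard to find, whereas triangulated categories supply many $n$-cluster tilting subcategories. It turns out that, in the algebraic case, all of the latter come from the former.

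\begin{theorem}\label{theorem.higher}
Let $n \geqslant 1$, and let $\M$ be an essentially small additive category over a field $k$. The following are equivalent, where all categories are $k$-linear:
\begin{enumerate}
\item[(a)] $\M$ is equivalent to the stable category of an $n$-abelian category with enough projectives and enough injectives, in which these two classes coincide.
\item[(b)] $\M$ is equivalent to an $n$-cluster tilting subcategory of an algebraic triangulated category.
\end{enumerate}
\end{theorem}

We now describe the proofs, section by section.

In Section \ref{section.2}, we take a dg category with a $t$-structure and freely attach a morphism $s : J \to Y$ with a prescribed differential, where $J$ lies in degrees $\geqslant 0$ and $Y$ in degrees $\leqslant 0$. We prove in Theorem \ref{theorem.attach} that the $t$-structure extends to the triangulated category generated by the result. The difficulty is to truncate an object in finitely many steps. We do this by presenting it with a matrix which is linear in $s$, and then reducing the size of that matrix.

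In Section \ref{section.3}, we embed $\T$ in a triangulated category with a $t$-structure, in such a way that the embedding has a right adjoint $\delta$. We then attach morphisms until $\delta$ becomes bijective on the extension groups of the heart. At that point, the heart is the desired abelian category, see Theorem \ref{theorem.abelian}.

In Section \ref{section.4}, we deduce Theorem \ref{theorem.higher}. We also return to the case $n = 0$, where Proposition \ref{proposition.ore} exhibits a restriction on stable categories beyond the one found in \cite{Gulisz0}.

Finally, in Section \ref{section.5}, we pass to rings. We complete the proof of Theorem \ref{theorem.main}, construct $n$-abelian categories with additive generators, and state two questions that our method leaves open.

Several ideas in the proof have older sources. Attaching morphisms to dg categories, and doing so transfinitely, is standard, see \cite{Drinfeld, Tabuada}. Linear presentations are a form of Higman's trick \cite{Higman}, and our reduction step resembles the foldings of Stallings \cite{Stallings}. The closest results to Theorem \ref{theorem.attach} that we know are those of Waldhausen \cite{Waldhausen} on the regular coherence of generalized free products of rings, and of Burklund and Levy \cite{BL}, who extend bounded $t$-structures along functors that are fully faithful on the heart and have generating image. We need unbounded $t$-structures, and functors which are not full on the heart.

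\subsection{Conventions and preliminaries}\label{subsection.1.1}

We fix a field $k$. All categories and functors are $k$-linear, all categories are essentially small, and an unadorned tensor product is taken over $k$. Subcategories are full and closed under isomorphisms. Modules are right modules, differentials have degree $1$, and $gf$ means $f$ followed by $g$. We write $\overline{\A}$ and $\underline{\A}$ for the quotients of an additive category $\A$ by the morphisms that factor through an injective and a projective object, respectively.

For dg categories, we refer to \cite{BK, Keller}. Let $\DD$ be a small dg category. A dg $\DD$-module $N$ is a \textit{finite cell module} if, as a graded module, it is free on homogeneous elements $x_{i} \in N(A_{i})$, for $1 \leqslant i \leqslant t$, such that $dx_{i}$ lies in the submodule generated by $x_{1}, \ldots, x_{i-1}$. These modules form a dg category $\cell \DD$, for which we take the small model given by twisted complexes. We identify an object $A$ with the module $\DD(-,A)$. The category $H^{0}(\cell \DD)$ is triangulated, it is generated by the objects of $\DD$ under shifts and cones, and in it we have $\Hom(A,N[i]) = H^{i}N(A)$.

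We call $\DD$ \textit{pretriangulated} if $H^{0}(\DD) \to H^{0}(\cell \DD)$ is an equivalence, and then we identify these two categories. The dg category $\cell \DD$ is always pretriangulated. A triangulated category is algebraic if and only if it is triangle equivalent to $H^{0}(\DD)$ for some pretriangulated $\DD$.

For $t$-structures $(\D^{\leqslant 0}, \D^{\geqslant 0})$, we follow \cite{BBD}. They are not assumed to be bounded or nondegenerate. The heart $\A = \D^{\leqslant 0} \cap \D^{\geqslant 0}$ is abelian, its short exact sequences correspond to the triangles with three terms in $\A$, and $\Ext^{1}_{\A}(X,Y) = \D(X,Y[1])$. A morphism in $\A$ is a monomorphism if and only if its cone lies in $\D^{\geqslant 0}$.

Given subcategories $\mathcal{X}$ and $\mathcal{Y}$ of a triangulated category $\D$, let $\mathcal{X} \ast \mathcal{Y}$ consist of the objects $N$ that admit a triangle $X \to N \to Y \to X[1]$ with $X \in \mathcal{X}$ and $Y \in \mathcal{Y}$. If $\mathcal{X}$ and $\mathcal{Y}$ are triangulated subcategories and $\D(\mathcal{X},\mathcal{Y}) = 0$, then $\mathcal{X} \ast \mathcal{Y}$ is a triangulated subcategory. Apply this to the image of a fully faithful exact functor $\iota : \T \to \D$ and its right orthogonal. It follows that the objects $X$ for which $\D(\iota(-),X)$ is representable form a triangulated subcategory. If this subcategory is all of $\D$, then $\iota$ has a right adjoint, which is exact.

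\section{Attaching a morphism}\label{section.2}

In this section, we show that a $t$-structure extends when a morphism is freely attached in the appropriate direction. We fix a small pretriangulated dg category $\DD$, a $t$-structure on $\D = H^{0}(\DD)$, and
\[
J \in \D^{\geqslant 0}, \qquad Y \in \D^{\leqslant 0}, \qquad \text{a cocycle } \varepsilon \in \DD(J,Y) \text{ of degree } 1.
\]

\subsection{The construction}

Let $\EE$ be the dg category obtained from $\DD$ by freely adjoining a morphism $s : J \to Y$ of degree $0$ with $ds = \varepsilon$. It has the same objects as $\DD$, and its morphisms are linear combinations of words $f_{0} s f_{1} s \cdots s f_{r}$ with the $f_{i}$ in $\DD$. We set $\E = H^{0}(\cell \EE)$, and we denote by $\Phi = - \otimes_{\DD} \EE$ both the dg functor $\cell \DD \to \cell \EE$ and the exact functor $\D \to \E$ that it induces.

For $M \in \cell \DD$ and $A \in \DD$, we have, as graded vector spaces,
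\begin{equation}\label{equation.words}
(\Phi M)(A) = M(A) \oplus \bigoplus_{r \geqslant 1} M(Y) \otimes \DD(Y,J)^{\otimes (r-1)} \otimes \DD(A,J),
\end{equation}
where $r$ counts the occurrences of $s$. The differential is the sum of the tensor product differential and of terms that lower $r$ by one.

Let $\E^{\leqslant 0}$ be the closure of $\Phi(\D^{\leqslant 0})$ under extensions in $\E$. For an integer $m$, let $\E^{\geqslant m}$ consist of the objects $N$ such that $H^{i}N(A) = 0$ for all $i < m$ and all $A \in \D^{\leqslant 0}$. Our goal is to prove that these subcategories form a $t$-structure.

\subsection{Linear presentations}

Let $E$ be the finite cell $\DD$-module with generators $y \in E(Y)$ and $e \in E(J)$ of degree $0$, where $dy = 0$ and $de = y\varepsilon$. It fits into a triangle
\[
Y \longrightarrow E \overset{\pi}{\longrightarrow} J \longrightarrow Y[1].
\]
The element $e \otimes 1 - y \otimes s$ of $(\Phi E)(J)$ is a cocycle. Hence it defines a morphism $\sigma : \Phi J \to \Phi E$, and $\Phi(\pi) \sigma = 1$.

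A \textit{linear presentation} is a closed morphism $c : U \otimes E \to M$ of degree $0$, where $M \in \cell \DD$ and $U$ is a complex of finite total dimension. It determines
\[
\theta_{c} = \Phi(c) (U \otimes \sigma) : U \otimes \Phi J \longrightarrow \Phi M, \qquad N_{c} = \cone (\theta_{c}).
\]
Explicitly, for $u \in U$ and a morphism $f$ in $\EE$ with codomain $J$,
\begin{equation}\label{equation.theta}
\theta_{c}(u \otimes f) = c(u \otimes e) \otimes f - c(u \otimes y) \otimes sf.
\end{equation}
The isomorphism class of $N_{c}$ in $\E$ depends only on the class of $c$ in $\D$. It does not change if we replace $U$ by its cohomology along a homotopy equivalence. We call $c$ \textit{reduced} if the morphism of complexes
\[
U \longrightarrow M(Y), \qquad u \longmapsto c(u \otimes y),
\]
is injective on cohomology.

\begin{lemma}\label{lemma.reduced}
If $c : U \otimes E \to M$ is reduced and $M \in \D^{\geqslant m}$, then $N_{c} \in \E^{\geqslant m}$.
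\end{lemma}

\begin{proof}
Let $A \in \D^{\leqslant 0}$. The complex $N_{c}(A)$ is the cone of $U \otimes (\Phi J)(A) \to (\Phi M)(A)$. For $r \geqslant 0$, let $F_{r}$ be spanned by the words in $(\Phi M)(A)$ with at most $r$ occurrences of $s$, and the words in $U \otimes (\Phi J)(A)$ with at most $r-1$ occurrences. By \eqref{equation.words} and \eqref{equation.theta}, this is an exhaustive filtration by subcomplexes, $F_{0} = M(A)$, and
\[
F_{r}/F_{r-1} \simeq \cone \big( U \to M(Y) \big) \otimes \DD(Y,J)^{\otimes (r-1)} \otimes \DD(A,J) \qquad \text{for } r \geqslant 1.
\]
Since $A, Y \in \D^{\leqslant 0}$, the complexes $M(A)$ and $M(Y)$ have cohomology in degrees $\geqslant m$, while $\DD(Y,J)$ and $\DD(A,J)$ have cohomology in degrees $\geqslant 0$. Since $c$ is reduced, the cohomology of the displayed cone is a quotient of that of $M(Y)$. By the K\"unneth formula, every factor of the filtration has cohomology in degrees $\geqslant m$. Hence so does $N_{c}(A)$.
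\end{proof}

The differential of a finite cell $\EE$-module may involve arbitrarily long words in $s$. We can make it linear by introducing a generator for each initial part of these words.

\begin{lemma}\label{lemma.linear}
Every object of $\E$ is isomorphic to $N_{c}$ for some linear presentation $c$.
\end{lemma}

\begin{proof}
Let $N$ be a finite cell $\EE$-module with generators $x_{1}, \ldots, x_{t}$. Let $N^{\circ}$ be the graded $\DD$-submodule that they generate, which is free. By separating the last occurrence of $s$ in a word, we obtain a decomposition of graded $\DD$-modules
\begin{equation}\label{equation.last}
N = N^{\circ} \oplus \big( N(Y) \otimes ks \otimes \DD(-,J) \big).
\end{equation}
For a graded subspace $V$ of $N(Y)$, we set $M_{V} = N^{\circ} \oplus ( V \otimes ks \otimes \DD(-,J) )$.

We assign weights $w_{i} \geqslant 0$ to the $x_{i}$, and the weight $w_{i} + r$ to a word $x_{i} f_{0} s \cdots s f_{r}$. Let $N_{\leqslant w}$ be spanned by the words of weight at most $w$. By choosing the $w_{i}$ successively, we can arrange that $dx_{i} \in N_{\leqslant w_{i} - 1}$. Then each $N_{\leqslant w}$ is a dg $\DD$-submodule of $N$.

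We claim that any finite set of homogeneous elements of $N$ lies in $M_{V}$ for some finite dimensional $V$ with $V \subseteq M_{V}(Y)$. A sum of two such subspaces $V$ is again one, so it is enough to consider a single element of $N_{\leqslant w}$. We use induction on $w$, starting from $N_{\leqslant -1} = 0$. By \eqref{equation.last}, the element is a finite sum $x + \sum_{j} v_{j} s f_{j}$ with $x \in N^{\circ}$, with $f_{j}$ in $\DD$, and with $v_{j} \in N_{\leqslant w-1}(Y)$ homogeneous. If $V'$ works for the elements $v_{j}$, then $V = V' + \sum_{j} k v_{j}$ works for the given one. This proves the claim.

Choose such a $V$ for $dx_{1}, \ldots, dx_{t}$, and set $U = V + dV$ and $M = M_{U}$. The formula
\begin{equation}\label{equation.leibniz}
d(vs) = (dv)s + (-1)^{|v|} v \varepsilon
\end{equation}
shows that $d(M_{V}) \subseteq M$. Therefore $U \subseteq M(Y)$, and a second use of \eqref{equation.leibniz} shows that $M$ is a dg $\DD$-submodule of $N$.

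Next, we check that $M$ is a finite cell module. Choose a homogeneous basis $u_{1}, \ldots, u_{q}$ of $U$ such that each subcomplex $U \cap N_{\leqslant w}(Y)$ is spanned by an initial segment, and $du_{j}$ lies in the span of $u_{1}, \ldots, u_{j-1}$. This is possible by listing the boundaries first in each factor of the filtration. The graded module $M$ is free on the elements $x_{i}$ and $u_{j}s$. Give $u_{j}s$ the weight $w+1$, where $w$ is minimal with $u_{j} \in N_{\leqslant w}$. By \eqref{equation.last}, the module $M \cap N_{\leqslant w}$ is generated by the generators of weight at most $w$. In particular, $dx_{i}$ and $u_{j}$ are combinations of generators of smaller weight than $x_{i}$ and $u_{j}s$, respectively. Order the generators by weight, keeping the order of the $u_{j}$. Then \eqref{equation.leibniz} shows that $M \in \cell \DD$.

Define $c : U \otimes E \to M$ by $c(u \otimes y) = u$ and $c(u \otimes e) = us$. It is closed, again by \eqref{equation.leibniz}. We have $\theta_{c}(u_{j} \otimes 1) = u_{j}s \otimes 1 - u_{j} \otimes s$, and the second term involves only generators of smaller weight than $u_{j}s$. Hence the elements $x_{i} \otimes 1$ and $\theta_{c}(u_{j} \otimes 1)$ form a basis of the graded $\EE$-module $\Phi M$. The multiplication $\Phi M \to N$ sends the former to $x_{i}$ and the latter to zero. Thus,
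\[
0 \longrightarrow U \otimes \Phi J \overset{\theta_{c}}{\longrightarrow} \Phi M \longrightarrow N \longrightarrow 0
\]
is an exact sequence of dg modules which splits as a sequence of graded modules. Consequently, $N \simeq N_{c}$ in $\E$.
\end{proof}

\subsection{Extending the \texorpdfstring{$t$}{t}-structure}

We can now prove the main result of the section. The idea is that a presentation which is not reduced can be made smaller.

\begin{theorem}\label{theorem.attach}
The pair $(\E^{\leqslant 0}, \E^{\geqslant 0})$ is a $t$-structure on $\E$, and $\Phi : \D \to \E$ is $t$-exact.
\end{theorem}

\begin{proof}
The inclusions $\E^{\leqslant 0}[1] \subseteq \E^{\leqslant 0}$ and $\E^{\geqslant 0}[-1] = \E^{\geqslant 1} \subseteq \E^{\geqslant 0}$ are clear. Since $\E(\Phi A, N) = H^{0}N(A)$, we also have $\E(\E^{\leqslant 0}, \E^{\geqslant 1}) = 0$. Moreover, $\Phi(\D^{\leqslant 0}) \subseteq \E^{\leqslant 0}$ by definition, and $\Phi(\D^{\geqslant 0}) \subseteq \E^{\geqslant 0}$ by Lemma \ref{lemma.reduced} with $U = 0$.

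By Lemma \ref{lemma.linear}, it remains to show that $N_{c} \in \E^{\leqslant 0} \ast \E^{\geqslant 1}$ for every linear presentation $c : U \otimes E \to M$. We may assume that $U$ has zero differential, and we use induction on $\dim U$.

Let $c_{1}$ be the composition of $c$ with the truncation $M \to \tau^{\geqslant 1} M$. The octahedral axiom gives a triangle
\[
\Phi(\tau^{\leqslant 0} M) \longrightarrow N_{c} \longrightarrow N_{c_{1}} \longrightarrow \Phi(\tau^{\leqslant 0} M)[1].
\]
As $\E^{\leqslant 0}$ is closed under extensions, we can replace $c$ by $c_{1}$, which does not change $U$. So assume that $M \in \D^{\geqslant 1}$.

Let $K$ be the kernel of $U \to H^{\ast}M(Y)$. If $K = 0$, then $N_{c} \in \E^{\geqslant 1}$ by Lemma \ref{lemma.reduced}. This includes the case $U = 0$. Otherwise, choose a graded complement $U'$ of $K$ in $U$. The restriction of $c$ to $K \otimes Y$ is zero in $\D$, so its restriction to $K \otimes E$ equals $g (K \otimes \pi)$ for some morphism $g : K \otimes J \to M$ in $\D$. Since $\Phi(\pi)\sigma = 1$, the restriction of $\theta_{c}$ to $K \otimes \Phi J$ equals $\Phi(g)$ in $\E$.

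Let $M'$ be a cone of $g$, and let $c'$ be the composition $U' \otimes E \to M \to M'$. Apply the octahedral axiom to
\[
K \otimes \Phi J \longrightarrow U \otimes \Phi J \overset{\theta_{c}}{\longrightarrow} \Phi M.
\]
It shows that $N_{c}$ is a cone of the induced morphism $U' \otimes \Phi J \to \Phi M'$, which is $\theta_{c'}$. Hence $N_{c} \simeq N_{c'}$. Since $\dim U' < \dim U$, the induction hypothesis applies.
\end{proof}

For example, let $\D$ be the bounded derived category of finite dimensional vector spaces, with $J = Y = k$ and $\varepsilon = 0$. Then the new heart is $\mod k[s]$. Repeating the construction gives the category of finitely presented modules over a free algebra. In these examples, $s$ is a monomorphism. This is a general phenomenon, which we will need in Section \ref{section.5}.

\begin{corollary}\label{corollary.mono}
Assume that $J$ and $Y$ lie in the heart of $\D$, that $Y \neq 0$, and that $\varepsilon = 0$. Then $s : \Phi J \to \Phi Y$ is a monomorphism in the heart of $\E$.
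\end{corollary}

\begin{proof}
Take $U = k$ and $M = Y$, and define $c$ by $c(y) = 1_{Y}$ and $c(e) = 0$. Then $\theta_{c} = -s$, and $c$ is reduced because $Y \neq 0$. By Lemma \ref{lemma.reduced}, the cone of $s$ lies in $\E^{\geqslant 0}$.
\end{proof}

\section{Stable categories of abelian categories}\label{section.3}

In this section, we construct the abelian category of Theorem \ref{theorem.main}. The argument also covers a one-sided situation, so we work in that generality. We fix a small pretriangulated dg category $\TT$ and set $\T = H^{0}(\TT)$. We also fix a \textit{suspended} subcategory $\U$ of $\T$, that is, one which contains $0$ and is closed under extensions and under $[1]$. The main case is $\U = \T$.

\subsection{Enlargements}

By an \textit{enlargement}, we mean a small pretriangulated dg category $\DD$, together with a dg functor $\iota : \TT \to \DD$ and a $t$-structure on $\D = H^{0}(\DD)$, which satisfy the following conditions:
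\begin{enumerate}[leftmargin=3.2em]
\item[(E1)] The functor $\iota : \T \to \D$ is fully faithful and has a right adjoint $\delta$.
\item[(E2)] $\iota(\T) \subseteq \D^{\geqslant 0}$.
\item[(E3)] $\delta(\D^{\leqslant 0}) \subseteq \U$, and every object of $\U$ is isomorphic to $\delta X$ for some $X$ in the heart.
\end{enumerate}
Note that (E2) puts $\iota(\T)$ inside $\D^{\geqslant m}$ for every $m$. This is why we allow degenerate $t$-structures, and why $\T$ itself needs no bounded $t$-structure.

A \textit{morphism of enlargements} is a dg functor $\Phi : \DD \to \DD'$ with $\Phi \iota = \iota'$, which is $t$-exact on $H^{0}$, and such that
\begin{equation}\label{equation.morphism}
\D(\iota T, X) \longrightarrow \D'(\iota' T, \Phi X)
\end{equation}
is bijective for all $T \in \T$ and $X \in \D$. The last condition gives $\delta' \Phi \simeq \delta$.

\begin{lemma}\label{lemma.initial}
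There exists an enlargement.
\end{lemma}

\begin{proof}
Let $\BB$ be the dg category obtained from $\TT$ by adding an object $Z_{T}$ for each $T \in \U$. We set $\BB(Z_{T},Z_{T}) = k$ and $\BB(A,Z_{T}) = \TT(A,T)$ for $A \in \TT$, with the evident composition, and all other morphism complexes involving the new objects are zero. Let $\DD = \cell \BB$, and let $\iota$ be the inclusion, which is fully faithful.

The finite direct sums of shifts of the $Z_{T}$ form a triangulated subcategory $\mathcal{Z}$ of $\D$, with $\D(\mathcal{Z}, \iota(\T)) = 0$. Hence $\D = \mathcal{Z} \ast \iota(\T)$. Let $\D^{\leqslant 0}$ consist of the finite sums of objects $Z_{T}[j]$ with $j \geqslant 0$. Let $\D^{\geqslant 0} = \mathcal{Z}^{\geqslant 0} \ast \iota(\T)$, where $\mathcal{Z}^{\geqslant 0}$ consists of the finite sums of objects $Z_{T}[j]$ with $j \leqslant 0$. This is a $t$-structure which satisfies (E2), and each $Z_{T}$ lies in its heart.

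The functors $\D(\iota(-), \iota T)$ and $\D(\iota(-), Z_{T})$ are represented by $T$. Thus, by Subsection \ref{subsection.1.1}, the right adjoint $\delta$ exists, and $\delta Z_{T} \simeq T$. This gives (E1) and (E3).
\end{proof}

Given an enlargement $\DD$, we call $(J,Y,\varepsilon)$ an \textit{admissible triple} if $J \in \D^{\geqslant 0}$, $\delta J = 0$, $Y \in \D^{\leqslant 0}$, and $\varepsilon \in \DD(J,Y)$ is a cocycle of degree $1$. Morphisms of enlargements preserve admissible triples.

\begin{lemma}\label{lemma.step}
Let $(J,Y,\varepsilon)$ be an admissible triple in an enlargement $\DD$, and let $\EE$ be as in Section \ref{section.2}. Then $\cell \EE$, with the $t$-structure of Theorem \ref{theorem.attach}, is an enlargement, and $\Phi : \DD \to \cell \EE$ is a morphism of enlargements.
\end{lemma}

\begin{proof}
Set $\iota' = \Phi \iota$. Since $\delta J = 0$, the complex $\DD(\iota T, J)$ is acyclic for every $T \in \TT$. Take $A = \iota T$ in \eqref{equation.words} and filter by $r$. All factors with $r \geqslant 1$ are acyclic, so \eqref{equation.morphism} is bijective.

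It follows that $\iota'$ is fully faithful, and that $\E(\iota'(-), \Phi X)$ is represented by $\delta X$. The objects $\Phi X$ generate $\E$ under shifts and cones, so $\iota'$ has a right adjoint $\delta'$, with $\delta' \Phi \simeq \delta$. This proves (E1). Condition (E2) and the second part of (E3) hold because $\Phi$ is $t$-exact. The first part of (E3) holds because $\E^{\leqslant 0}$ is the extension closure of $\Phi(\D^{\leqslant 0})$ and $\U$ is closed under extensions.
\end{proof}

\begin{lemma}\label{lemma.colimit}
Let $(\DD_{\alpha})$ be a nonempty directed system of enlargements, and let $\DD$ be its colimit as a dg category. Then $\DD$ is an enlargement, and the functors $\DD_{\alpha} \to \DD$ are morphisms of enlargements.
\end{lemma}

\begin{proof}
Cohomology commutes with directed colimits, so $\D$ is the colimit of the categories $\D_{\alpha}$. Every morphism in $\D$ comes from some $\D_{\alpha}$, where it has a cone, and dg functors preserve shifts and cones. Hence $\DD$ is pretriangulated.

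Let $\D^{\leqslant 0}$ and $\D^{\geqslant 0}$ consist of the objects isomorphic to images of objects of some $\D_{\alpha}^{\leqslant 0}$ and $\D_{\alpha}^{\geqslant 0}$, respectively. The transition functors are $t$-exact, so the required orthogonality and the truncation triangles pass to the colimit. Finally, for $X \in \D_{\alpha}$, the space $\D(\iota T, X)$ is a colimit along the bijections \eqref{equation.morphism}, and so it is identified with $\D_{\alpha}(\iota T, X)$. Therefore $\iota$ is fully faithful and has a right adjoint, which agrees with $\delta_{\alpha}$ on $\D_{\alpha}$. Conditions (E2) and (E3) follow.
\end{proof}

\begin{proposition}\label{proposition.saturated}
There is an enlargement $\DD$, with heart $\A$, such that:
\begin{enumerate}
\item[(a)] $\D(J,Y[1]) = 0$ whenever $J \in \D^{\geqslant 0}$, $\delta J = 0$ and $Y \in \D^{\leqslant 0}$.
\item[(b)] If $J, Y \in \A$ satisfy $\delta J = 0$ and $Y \neq 0$, then there is a monomorphism $J \to Y$ in $\A$.
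\end{enumerate}
\end{proposition}

\begin{proof}
Given an enlargement $\DD_{i}$, well-order the set of its admissible triples. Attach a morphism for the image of each of them in turn, using Lemma \ref{lemma.step} at successor ordinals and Lemma \ref{lemma.colimit} at limit ordinals. This gives a morphism of enlargements $\DD_{i} \to \DD_{i+1}$. Start from the enlargement $\DD_{0}$ of Lemma \ref{lemma.initial}, and let $\DD$ be the colimit of $\DD_{0} \to \DD_{1} \to \DD_{2} \to \cdots$.

Consider a morphism $J \to Y[1]$ as in (a). After replacing $J$ and $Y$ by isomorphic objects, we may assume that they come from $\D_{i}^{\geqslant 0}$ and $\D_{i}^{\leqslant 0}$, and that the morphism is represented by a cocycle $\varepsilon \in \DD_{i}(J,Y)$ of degree $1$. We have $\delta_{i} J \simeq \delta J = 0$, so $(J,Y,\varepsilon)$ is admissible. Hence $\varepsilon$ is a coboundary in $\DD_{i+1}$, which proves (a).

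For (b), we may assume that $J$ and $Y$ come from the heart of some $\D_{i}$, since the functors $\D_{i} \to \D$ commute with truncations. Then $(J,Y,0)$ is admissible. The object $Y$ is nonzero at every stage, because it is nonzero in $\D$. By Corollary \ref{corollary.mono}, the morphism attached for this triple is a monomorphism in the heart at the stage where it is attached. It remains one in $\A$, by $t$-exactness.
\end{proof}

\subsection{Their hearts}

We now show that the heart in Proposition \ref{proposition.saturated} has the stable category that we want.

\begin{theorem}\label{theorem.abelian}
Let $\U$ be a suspended subcategory of an algebraic triangulated category $\T$. There is an abelian category $\A$ with the following properties:
\begin{enumerate}
\item[(a)] $\A$ has enough injectives, and every injective object of $\A$ is projective.
\item[(b)] There is an equivalence $\overline{\A} \approx \U$ which takes the cosyzygy functor to $[1]$ and short exact sequences to triangles.
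\item[(c)] Every injective object of $\A$ is a direct summand of every nonzero object of $\A$.
\end{enumerate}
If $\U = \T$, then $\A$ is Frobenius and $\overline{\A} \approx \T$ is a triangle equivalence.
\end{theorem}

\begin{proof}
Let $\DD$ and $\A$ be as in Proposition \ref{proposition.saturated}. By (E3), $\delta$ restricts to a dense functor $\A \to \U$. It takes short exact sequences to triangles, since $\delta : \D \to \T$ is exact.

For $X \in \A$, complete the counit of the adjunction to a triangle
\[
\iota \delta X \longrightarrow X \longrightarrow J \longrightarrow \iota \delta X [1].
\]
Then $\delta J = 0$ by (E1), and $J \in \D^{\geqslant 0}$ by (E2). Hence, for $Y \in \A$, Proposition \ref{proposition.saturated}(a) applied to $Y$ and $Y[1]$ gives $\D(J,Y[1]) = \D(J,Y[2]) = 0$. From the long exact sequence of the triangle, we conclude that $\A(X,Y) \to \T(\delta X, \delta Y)$ is surjective, and that $\delta$ induces a bijection
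\begin{equation}\label{equation.ext}
\Ext^{1}_{\A}(X,Y) \longrightarrow \T(\delta X, \delta Y[1]).
\end{equation}

Let $\Q$ consist of the objects $Q \in \A$ with $\delta Q = 0$. By \eqref{equation.ext}, they are both projective and injective. Given $X \in \A$, choose $X' \in \A$ and an isomorphism $\delta X' \to \delta X[1]$. By \eqref{equation.ext}, this isomorphism comes from the class $\xi$ of a short exact sequence
\[
0 \longrightarrow X \longrightarrow Q \longrightarrow X' \longrightarrow 0,
\]
and then $\delta Q = 0$. Thus, every object embeds in one of $\Q$. In particular, every injective object is a direct summand of an object of $\Q$, so it lies in $\Q$. This proves (a).

Let $f : X \to Y$ be a morphism in $\A$ with $\delta f = 0$. The pushout of $\xi$ along $f$ is sent to zero by \eqref{equation.ext}. Hence it splits, so $f$ factors through $X \to Q$. Conversely, $\delta$ annihilates every morphism that factors through $\Q$. Therefore $\delta$ induces an equivalence $\overline{\A} \approx \U$. The object $X'$ is a cosyzygy of $X$. By the naturality of connecting morphisms, the isomorphisms $\delta \xi : \delta X' \to \delta X[1]$ are natural in $X$, and they identify the image of the triangle in $\overline{\A}$ defined by a short exact sequence with the corresponding triangle in $\T$. This proves (b). Item (c) follows from Proposition \ref{proposition.saturated}(b).

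Finally, suppose that $\U = \T$. Given $X \in \A$, we can also choose $X'' \in \A$ and an isomorphism $\delta X \to \delta X''[1]$. By \eqref{equation.ext}, it yields an epimorphism onto $X$ from an object of $\Q$. Hence $\A$ has enough projectives, and these are exactly the objects of $\Q$. So $\A$ is Frobenius, and the equivalence in (b) is a triangle equivalence.
\end{proof}

There is a dual statement, obtained by applying Theorem \ref{theorem.abelian} to $\T^{\op}$. A subcategory of $\T$ which contains $0$ and is closed under extensions and $[-1]$ is the projectively stable category of an abelian category with enough projectives, all of which are injective.

\section{Stable categories of \texorpdfstring{$n$}{n}-abelian categories}\label{section.4}

In this section, we prove Theorem \ref{theorem.higher}, and then compare it with what happens when $n = 0$. As in \cite{Gulisz0, Guliszn}, projective and injective objects of an additive category are defined with respect to all of its epimorphisms and monomorphisms.

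\subsection{The case of positive \texorpdfstring{$n$}{n}}\label{subsection.4.1}

Let $n \geqslant 1$. A subcategory $\C$ of an abelian category is \textit{$n$-cluster tilting} if it is functorially finite, generating and cogenerating, and
\[
\C = \{ X \mid \Ext^{i}(X,\C) = 0 \text{ for } 0 < i < n \} = \{ X \mid \Ext^{i}(\C,X) = 0 \text{ for } 0 < i < n \}.
\]
For a triangulated category, one uses $\Hom(X,Y[i])$ in place of $\Ext^{i}(X,Y)$ and omits the words ``generating and cogenerating''. By \cite[Theorem 3.16]{Jasso}, an $n$-cluster tilting subcategory of an abelian category is $n$-abelian. Conversely, every $n$-abelian category $\C$ is equivalent to an $n$-cluster tilting subcategory of an abelian category, by \cite[Corollary 1.3]{Kvamme} and \cite[Theorem A]{EN}. This abelian category is a Serre quotient of $\mod \C$, so it is $k$-linear.

We will use the following standard observations.

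\begin{lemma}\label{lemma.cluster}
Let $\A$ be an abelian category.
\begin{enumerate}
\item[(a)] An $n$-cluster tilting subcategory $\C$ of $\A$ has the same projective objects as $\A$, and it has enough of them if and only if $\A$ does. The same holds for injective objects.
\item[(b)] If $\A$ is Frobenius, then taking preimages along $\A \to \underline{\A}$ gives a bijection from the $n$-cluster tilting subcategories of $\underline{\A}$ to those of $\A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\C$ is cogenerating, a morphism in $\C$ is an epimorphism in $\C$ if and only if it is one in $\A$. Hence a projective object of $\A$, which necessarily lies in $\C$, is projective in $\C$. Conversely, let $P$ be projective in $\C$, and let $X \to P$ be an epimorphism in $\A$. Choose an epimorphism $C \to X$ with $C \in \C$. Then $C \to P$ splits, and so does $X \to P$. Thus $P$ is projective in $\A$. The remaining assertions follow because $\C$ is generating, and by duality.

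(b) We have $\Ext^{i}_{\A}(X,Y) \simeq \underline{\A}(X,Y[i])$ for $i \geqslant 1$, so the orthogonality conditions correspond, and each $n$-cluster tilting subcategory of $\A$ is the preimage of its image. A preimage contains all projective and injective objects, so it is generating and cogenerating. Approximations in $\A$ give approximations in $\underline{\A}$. Conversely, suppose that $C \to X$ represents a right approximation in $\underline{\A}$, and that $P \to X$ is an epimorphism with $P$ projective. Then $C \oplus P \to X$ is a right approximation in $\A$. Left approximations are treated dually.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem.higher}]
Assume (a), and realize the $n$-abelian category $\C$ as an $n$-cluster tilting subcategory of an abelian category $\A$. By Lemma \ref{lemma.cluster}, the category $\A$ is Frobenius, and $\underline{\C}$ is an $n$-cluster tilting subcategory of the algebraic triangulated category $\underline{\A}$.

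Assume (b), and let $\T$ be the ambient triangulated category. By Theorem \ref{theorem.abelian}, we may take $\T = \underline{\A}$ with $\A$ a Frobenius abelian category. By Lemma \ref{lemma.cluster}, the preimage $\C$ of $\M$ is $n$-cluster tilting in $\A$, and hence $n$-abelian. It has enough projectives and injectives, which coincide, and $\underline{\C} \approx \M$.
\end{proof}

If $\M[n] = \M$, then the category $\C$ in this proof is closed under $n$\textsuperscript{th} syzygies and cosyzygies, so it is Frobenius in the sense of \cite[Section 5]{Jasso}. These subcategories $\M$ are the ones on which Geiss, Keller and Oppermann \cite{GKO} construct $(n+2)$-angulations. Thus, whenever their construction is applied to an algebraic triangulated category over a field, the resulting category is the stable category of a Frobenius $n$-abelian category.

\subsection{The case \texorpdfstring{$n = 0$}{n = 0}}

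Recall from \cite{Gulisz0} that an additive and idempotent complete category $\C$ is \textit{$0$-abelian} if the categories $\mod \C$ and $\mod \C^{\op}$ of finitely presented functors are abelian of global dimension at most $1$. If such a category has enough injectives, then $\overline{\C}$ has $0$-cokernels, by \cite[Proposition 4.17]{Gulisz0}. In view of Theorem \ref{theorem.higher}, one might expect every category with $0$-cokernels to occur. This is not so.

\begin{proposition}\label{proposition.ore}
Let $\C$ be a $0$-abelian category with enough injectives, and let $X \in \C$. If $\Gamma = \overline{\C}(X,X)$ is a domain, then $a\Gamma \cap b\Gamma \neq 0$ for all nonzero $a, b \in \Gamma$.
\end{proposition}

\begin{proof}
Let $F = \mathsf{E}_{\C}(-,X) \in \mod \C$ be the functor defined in \cite[Subsection 4.2]{Gulisz0}. By its construction and \cite[Proposition 4.1]{Gulisz0}, there is an epimorphism $\psi : P \to F$ with $P$ both projective and injective in $\mod \C$. By \cite[Theorem 4.16]{Gulisz0}, we have $\End(F) \simeq \Gamma$, so $F$ is indecomposable. Since $\gldim(\mod \C) \leqslant 1$, quotients of injective objects are injective. In particular, $F$ is injective, and the image of $a : F \to F$ is a nonzero direct summand of $F$. So $a$ is an epimorphism, and there is a morphism $u : P \to F$ with $au = b\psi$.

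The image of $(u,-\psi) : P \to F \oplus F$ is nonzero and injective, so it is the image of a nonzero idempotent $2 \times 2$ matrix over $\Gamma$. This matrix is annihilated by the row $(a,b)$. A nonzero column of it gives a relation $ac + bd = 0$ with $c$ and $d$ not both zero. As $\Gamma$ is a domain, $ac$ is a nonzero element of $a\Gamma \cap b\Gamma$.
\end{proof}

For instance, the free algebra $k \langle x,y \rangle$ is hereditary, so $\proj k \langle x,y \rangle$ is $0$-abelian by \cite[Theorem 5.3]{Gulisz0}. By Proposition \ref{proposition.ore}, it is not the injectively stable category of a $0$-abelian category with enough injectives.

\section{Stable categories of modules over rings}\label{section.5}

In this section, we use property (c) of Theorem \ref{theorem.abelian} to identify the abelian category with a category of modules, and we draw the consequences for $n$-abelian categories with additive generators.

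For a ring $\Lambda$, let $\mod \Lambda$ be its category of finitely presented modules. We say that $\Lambda$ is \textit{coherent} if $\mod \Lambda$ and $\mod \Lambda^{\op}$ are abelian. We say that it is \textit{self-FP-injective} if $\Ext^{1}(M,\Lambda) = 0$ for every finitely presented right or left module $M$. Rings with both properties are coherent analogues of quasi-Frobenius rings, and they were studied by Stenstr\"om \cite{Stenstrom} and Colby \cite{Colby}.

\subsection{Stable module categories}

\begin{proof}[Proof of Theorem \ref{theorem.main}]
If $\T = 0$, take $\Lambda = k$. Otherwise, let $\A$ be the Frobenius abelian category given by Theorem \ref{theorem.abelian} for $\U = \T$. Choose a nonzero projective object $G \in \A$, and set $\Lambda = \End(G)$.

By Theorem \ref{theorem.abelian}(c), every projective object is a direct summand of $G$. Hence every object of $\A$ is both a quotient and a subobject of $G$. As $G$ is projective and injective, we obtain equivalences
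\[
\A(G,-) : \A \longrightarrow \mod \Lambda, \qquad \A(-,G) : \A^{\op} \longrightarrow \mod \Lambda^{\op},
\]
each of which sends $G$ to $\Lambda$. So $\Lambda$ is coherent, and it is injective in $\mod \Lambda$ and in $\mod \Lambda^{\op}$. Since finitely presented modules are closed under extensions, $\Lambda$ is self-FP-injective. Moreover, $\stmod \Lambda \approx \underline{\A} \approx \T$ as triangulated categories.

Finally, let $f \in \Lambda$ be nonzero, and write $f = mp$ with $p : G \to I$ an epimorphism and $m : I \to G$ a monomorphism. By Theorem \ref{theorem.abelian}(c), there is a monomorphism $j : G \to I$. Since $G$ is projective, $j = pa$ for some $a \in \Lambda$. Since $G$ is injective, $bmj = 1$ for some $b \in \Lambda$. Then $bfa = 1$, so $\Lambda$ is simple.
\end{proof}

In particular, the bounded derived category of coherent sheaves on any variety over $k$ is a stable module category, and so is the perfect derived category of any dg $k$-algebra. One cannot replace ``coherent'' by ``noetherian'' in Theorem \ref{theorem.main}, even if simplicity is dropped. Indeed, a noetherian self-FP-injective ring is quasi-Frobenius, so the Grothendieck group of its stable module category is finitely generated. This fails for the derived category of a complex elliptic curve.

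\subsection{\texorpdfstring{$n$}{n}-Abelian categories with additive generators}

In \cite[Sections 7 and 8]{Guliszn}, Gulisz extended the higher Auslander correspondence to coherent rings. The next result shows that every $n$-cluster tilting object of an algebraic triangulated category gives rise to a ring in this correspondence.

\begin{corollary}\label{corollary.auslander}
Let $n \geqslant 1$, and let $T$ be an object of an algebraic triangulated category $\T$ such that $\add T$ is $n$-cluster tilting. Then there are a coherent $k$-algebra $\Gamma$ and an idempotent $e \in \Gamma$ such that:
\begin{enumerate}
\item[(a)] $\proj \Gamma$ is $n$-abelian and $\gldim(\mod \Gamma) \leqslant n+1 \leqslant \domdim(\mod \Gamma)$.
\item[(b)] $\Gamma / \Gamma e \Gamma \simeq \End_{\T}(T)$.
\item[(c)] $e \Gamma e$ is simple, coherent and self-FP-injective, and $\stmod (e \Gamma e) \approx \T$.
\end{enumerate}
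\end{corollary}

\begin{proof}
Write $\T = \stmod \Lambda$ as in Theorem \ref{theorem.main}, and regard $T$ as a $\Lambda$-module. Let $\C$ be the preimage of $\add T$ in $\mod \Lambda$. If $X \in \C$, then $1_{X}$ is the sum of a morphism that factors through $\add T$ and one that factors through a projective module. Hence $\C = \add(\Lambda \oplus T)$.

Let $\Gamma = \End_{\Lambda}(\Lambda \oplus T)$, and let $e$ be the projection onto $\Lambda$. Then (b) and (c) hold, and $\proj \Gamma \approx \C$. By Lemma \ref{lemma.cluster}, this category is $n$-abelian with enough injectives. By \cite[Theorem 7.14]{Guliszn}, such a category $\C$ is coherent and satisfies $\gldim(\mod \C) \leqslant n+1 \leqslant \domdim(\mod \C)$. This gives (a) and the coherence of $\Gamma$.
\end{proof}

For example, let $(Q,W)$ be a quiver with potential whose Jacobian algebra is finite dimensional. Amiot \cite{Amiot} constructed an algebraic triangulated category with a $2$-cluster tilting object whose endomorphism algebra is this Jacobian algebra. By Corollary \ref{corollary.auslander}, that category is a stable module category, and the Jacobian algebra is a quotient $\Gamma / \Gamma e \Gamma$ of a ring for which $\proj \Gamma$ is $2$-abelian.

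We close with two questions that our method does not answer. The ground field is essential to the arguments of Section \ref{section.2}, notably in the K\"unneth formula. Also, the construction of Section \ref{section.3} makes every injective object projective, so it says nothing about the problem on categories of finite global dimension posed in \cite[Subsection 4.4]{Gulisz0}.
\begin{enumerate}[leftmargin=3.2em]
\item[(Q1)] Is every algebraic triangulated category, not necessarily linear over a field, the stable category of a Frobenius abelian category?
\item[(Q2)] Which categories are the stable categories of abelian categories of finite global dimension, and does Proposition \ref{proposition.ore} have an analogue for them?
\end{enumerate}

\end{document}
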